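# Atomic bases of cluster algebras exist exactly in tame type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cerulli Irelli proved that cluster algebras of type $A_2^{(1)}$ have atomic bases. We treat all skew-symmetrizable types with arbitrary coefficients. Some algebra between the cluster algebra and its upper cluster algebra has an atomic basis if and only if $|b_{ij}b_{ji}|\le4$ in every seed. We also complete the classification of dense $g$-vector fans, which includes a conjecture of Plamondon and Yurikusa.

## 1. Introduction

Let $B$ be a skew-symmetrizable $n\times n$ integer matrix and $\mathbb P$ any semifield. Let $\mathcal A\subseteq\mathcal U$ be the cluster algebra and upper cluster algebra over $\mathbb{ZP}$ of a seed with exchange matrix $B$ and arbitrary coefficients in $\mathbb P$. An *intermediate algebra* is a $\mathbb{ZP}$-algebra $\mathcal R$ with $\mathcal A\subseteq\mathcal R\subseteq\mathcal U$.

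An element of $\mathcal R$ is *positive* if its Laurent expansion in every cluster has coefficients in $\mathbb{NP}$, where $\mathbb N=\mathbb Z_{\ge0}$. A nonzero positive element is *indecomposable* if it is not a sum of two nonzero positive elements. A $\mathbb{ZP}$-basis of $\mathcal R$ is *atomic* if its $\mathbb{NP}$-span is the set of positive elements. Such a basis consists of all indecomposable positive elements, up to factors in $\mathbb P$.

Call $B$ *tame* if every matrix $B'$ in its mutation class satisfies $|b'_{ij}b'_{ji}|\le4$ for all $i,j$, and *wild* otherwise. Every mutation-infinite matrix is wild. Let $Z(B)\subseteq\mathbb R^n$ be the closure of the union of the $g$-vector cones.

### Previous results

*Existence.* Atomic bases were constructed in tame rank 2 by Sherman and Zelevinsky [SZ], and in type $A_2^{(1)}$ by Cerulli Irelli [CI1]. Finite types and affine types $A$ and $C$ followed [CI2, DT, FT]. Mandel [Ma] proved that the theta functions of [GHKK] are atomic for a stronger notion of positivity. He observed that this notion agrees with the usual one when $Z(B)=\mathbb R^n$, as in affine type. Mandel and Qin [MQ] treated marked surfaces.

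*Nonexistence.* Lee, Li and Zelevinsky [LLZ2] proved that coefficient-free wild algebras of rank 2 have no atomic basis, disproving a conjecture of Fock and Goncharov. I know of no extension to connected types of higher rank. For wild $B$ one has $Z(B)\ne\mathbb R^n$ [Y3], but this only shows that Mandel's argument does not apply.

*Density.* The set $Z(B)$ is known in finite and affine type [RS], for surfaces and orbifolds [Y1, Y2], and in types $E_{6,7,8}^{(1,1)}$ [PY]. By the classification of Felikson, Shapiro and Tumarkin [FST], six connected tame types remain:
$$X_6,\quad X_7,\quad G_2^{(*,+)},\quad G_2^{(*,*)},\quad F_4^{(*,+)},\quad F_4^{(*,*)}.\tag{1}$$
The first two are the subject of [PY, Conjecture 1.3].

### New results

**Theorem A.**

1. If $B$ is wild, no intermediate algebra has an atomic basis. Indeed, its indecomposable positive elements, taken up to factors in $\mathbb P$, are linearly dependent over $\mathbb{ZP}$.
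2. If $B$ is tame, some intermediate algebra has an atomic basis, consisting of theta functions.

**Corollary.** If $\mathcal A=\mathcal U$, then $\mathcal A$ has an atomic basis if and only if $B$ is tame.

The equality $\mathcal A=\mathcal U$ holds for all locally acyclic cluster algebras [Mu2]. In particular, by [S1], a connected acyclic cluster algebra has an atomic basis if and only if it has finite or affine type.

**Theorem B.** Let $B$ be connected and tame. If $B$ has type $X_7$, or comes from a closed surface or orbifold with exactly one puncture, then $Z(B)$ is a closed half-space. Otherwise $Z(B)=\mathbb R^n$.

What is new is Theorem A(1) beyond rank 2, and Theorems A(2) and B for the six types (1). The deduction of A(2) from B adapts Mandel's argument to arbitrary coefficients. For tame $B$ with $\mathcal A\ne\mathcal U$, we do not determine all the intermediate algebras that have an atomic basis.

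For A(1), we enclose a region containing no $g$-vector cone by walls in finitely many hyperplanes. We then build an element whose negative coefficients cannot leave that region, using the identity
$$(t-1+t^{-1})(1+t)=t^2+t^{-1}.\tag{2}$$

## 2. Scattering diagrams

Write $\mathcal A_\bullet\subseteq\mathcal U_\bullet$ for the algebras with principal coefficients $y_1,\dots,y_n$, which are inverted. Choose a positive diagonal $D$ with $DB$ skew-symmetric, and put
$$\langle\nu,v\rangle=\nu^TDv,\qquad \hat y^\nu=y^\nu x^{B\nu},\qquad z_+=\max(z,0),\qquad z_-=\min(z,0).$$
Series lie in $\mathbb Z[x^{\pm1}][[y]][y^{-1}]$. *Degree* means total degree in $y$, and inequalities between series are coefficientwise. A point of a rational subspace is *generic* if it lies in no smaller rational subspace. The letter $Q$ denotes a generic point of $\mathbb R^n$.

A *wall with exponent* $\nu\in\mathbb N^n\setminus0$ is a closed rational polyhedral cone spanning $\nu^\perp$. Crossing it fixes the $y_i$ and acts by
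$$x^m\mapsto x^m(1+\hat y^\nu)^{\lambda(m)}.$$
Here $\lambda$ is the primitive integral form that vanishes on $\nu^\perp$ and is positive on the side from which one comes. Note that $\lambda(B\nu)=0$. Paths are required to cross walls transversally, at generic points of their hyperplanes.

A *broken line* for $m\in\mathbb Z^n$ is a piecewise linear path from infinity to $Q$. Each segment carries a monomial $cy^\mu x^q$ and has velocity $-q$. The first monomial is $x^m$. At a bend, the monomial is replaced by a term of its image under crossing all walls through that point. The sum of the final monomials of these lines is $\vartheta_{m,Q}$, with $\vartheta_{0,Q}=1$. Thus $\vartheta_{m,Q}\in x^m\mathbb N[[\hat y]]$ has lowest term $x^m$.

We use the following results of [GHKK].

**(F1)** (Theorems 1.12, 1.13.) There is a multiset $\mathfrak D(B)$ of walls, finite in each degree, for which the product of the crossings along a path depends only on its endpoints. It consists of the hyperplanes $e_i^\perp$ with exponents $e_i$, and of walls that do not contain $B\nu$, where $\nu$ is the exponent. It is unique up to equivalence.

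**(F2)** (Theorem 3.5.) Call a family of series $(f_Q)$ a *section* if its members are related by these products of crossings. Each $\vartheta_m$ is a section.

**(F3)** (Theorems 2.13, 5.11, Corollary 5.5.) The maximal $g$-vector cones, called *cluster chambers*, are unimodular, and each lies in an orthant. Their interiors meet no wall. Each facet is covered by walls and is shared with another cluster chamber. Mutation of the initial seed at $k$ transforms them by
$$v'_k=-v_k,\qquad v'_j=v_j+(b_{jk})_+(v_k)_++(-b_{jk})_+(v_k)_-\quad(j\ne k).\tag{3}$$

**(F4)** (Theorems 4.4, 4.9, Proposition 7.1.) Identify a section with its value on the positive orthant. Cluster monomials are theta functions. For $f\in\mathcal U_\bullet$ and $Q$ in a cluster chamber, $f_Q$ is the expansion of $f$ in that cluster, with each variable of $g$-vector $g$ replaced by $x^g$. If $\vartheta_m$ is a Laurent polynomial on the positive orthant, it is a positive element of $\mathcal U_\bullet$. We then call it *polynomial*.

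Every section has a unique, possibly infinite, expansion $f=\sum c_{\mu,m}y^\mu\vartheta_m$. As in [GHKK, Proposition 6.4] and [Ma],
$$c_{\mu,m}=\text{the coefficient of }y^\mu x^m\text{ in }f_Q,\quad\text{for }Q\text{ sufficiently near }m.\tag{4}$$
Indeed, for such $Q$ the ray $Q+\mathbb R_{\ge0}m$ crosses no wall below a given degree.

By (4), a product of theta functions has nonnegative theta coefficients. If the factors are polynomial, its expansion is therefore finite and involves only polynomial theta functions. In particular, if the negative orthant is a cluster chamber, then every $\vartheta_m$ is polynomial, because it occurs in a product of two cluster monomials.

Let $\sigma$ send the $y_i$ to the given coefficients in $\mathbb P$. By [FZ, Theorem 3.7], $\sigma$ sends each cluster variable of $\mathcal A_\bullet$ to a $\mathbb P$-multiple of the corresponding variable of $\mathcal A$. So it maps $\mathcal A_\bullet$ into $\mathcal A$ and $\mathcal U_\bullet$ into $\mathcal U$, and preserves positivity.

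## 3. The diagram near a subseed

Fix $J\subseteq\{1,\dots,n\}$. Let $B_J$ be the principal submatrix, let $v\mapsto\bar v$ be the projection to $\mathbb R^J$, and put $\rho=\sum_{k\notin J}e_k$. A wall is *inner* if its exponent is supported on $J$, and *outer* otherwise.

Set $y_k=0$ for $k\notin J$ and use uniqueness in (F1). As in [Mu1], we may then take the inner walls to be the preimages of the walls of $\mathfrak D(B_J)$. Write $\vartheta^J_m$ for the theta functions of the diagram of inner walls. They are computed by broken lines in $\mathbb R^J$, depend only on $\bar Q$, and satisfy $\vartheta^J_{m+\rho}=x^\rho\vartheta^J_m$.

**Lemma 1** (cf. [Mu1, Y3]). If $Q$ lies in a cluster chamber of $B$, then $\bar Q$ lies in a cluster chamber of $B_J$.

*Proof.* By (F3), $Q$ lies in a cluster chamber exactly when some path from the positive orthant to $Q$ meets the walls at only finitely many times. Project such a path. ∎

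Put $\Theta_\nu=y^\nu\vartheta^J_{B\nu}$ and $\Psi=\sum_{k\notin J}\Theta_{e_k}$. Let $P(Q)$ be the set of $\nu$ such that $\hat y^\nu$ occurs in $\Psi_Q$, and let $\Gamma(Q)$ be the monoid it generates. The line $L_Q=Q+\mathbb R\rho$ meets only outer walls.

**Lemma 2.**

(a) Every wall meeting $L_Q$ has its exponent in $\Gamma(Q)$.

(b) Every $\nu\in P(Q)$ is the exponent of a wall meeting $L_Q$.

*Proof.* We may assume $\rho\ne0$. Let $x^\rho\Phi_Q$ be the image of $x^\rho$ under the crossings along all of $L_Q$, traversed in direction $-\rho$.

A compact path, translated far enough by $\pm\rho$, meets no outer wall below a given degree. Inner crossings fix $x^\rho$. Path independence therefore shows that $\Phi$ is a section of the inner diagram. Its values lie in $\mathbb Z[[\hat y]]$, so $\Phi=\sum_{\nu\in\mathbb N^n}c_\nu\Theta_\nu$. Since $\lambda(\rho)>0$ at each crossing along $L_Q$, we have:

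> $(*)$ If $\nu\ne0$ is not a sum of two or more exponents of walls meeting $L_Q$, then the coefficient of $\hat y^\nu$ in $\Phi_Q$ is positive when $L_Q$ meets a wall with exponent $\nu$, and zero otherwise.

Write $\sum_{j\ge0}\Psi^j=\sum a_\nu\Theta_\nu$. Then $a_\nu\ge0$, and the value of this section at $Q$ has support $\Gamma(Q)$. We prove two statements by induction on the degree of $\nu$:

(i) if $a_\nu=0$, then $c_\nu=0$;

(ii) if $\nu\notin\Gamma(Q)$, then $L_Q$ meets no wall with exponent $\nu$.

By (ii) in lower degrees, $(*)$ applies whenever $\nu\notin\Gamma(Q)$.

Suppose $a_\nu=0$, and take $Q$ near $B\nu$. By (4), $\nu\notin\Gamma(Q)$. The line $L_Q$ meets no wall with exponent $\nu$. This is clear if $\nu$ is supported on $J$. Otherwise $\nu$ is not a unit vector and $L_Q$ meets $\nu^\perp$ near $B\nu$, so it follows from (F1). Now $(*)$ and (4) give $c_\nu=0$, proving (i).

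For any $Q$ with $\nu\notin\Gamma(Q)$, statement (i) and the positivity of the $\Theta$'s show that $\hat y^\nu$ does not occur in $\Phi_Q$. Then $(*)$ gives (ii). This proves (a).

Finally, $(*)$ always applies when $\sum_{k\notin J}\nu_k=1$. By (i), the corresponding part of $\Phi$ is $\sum_{k\notin J}c_{e_k}\Theta_{e_k}$. The wall $e_k^\perp$ gives $c_{e_k}>0$, and (b) follows. ∎

Assume now that the negative orthant of $\mathbb R^J$ is a cluster chamber of $B_J$. Let $P$ be the finite set $P(Q)$ for $\bar Q$ in that orthant, and define
$$K=\{v\in\mathbb R^n:\langle\nu,v\rangle>0\text{ for all }\nu\in P\}.$$
This open convex cone contains the open positive orthant and $\rho$. It is an analogue of Asai's neighbourhood of a presilting cone [A].

**Proposition 3.** No outer wall meets $K$. If $\nu\in P$ defines a facet of $K$, every generic point of that facet lies on a wall with exponent $\nu$.

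*Proof.* Let $v$ be a generic point of a rational hyperplane transverse to $\rho$, so that $v\in L_Q$ for some $Q$. The path $\bar v-s(1,\dots,1)$, $s\ge0$, reaches the negative orthant. It crosses only walls whose exponents $\nu'$ satisfy $\langle\nu',v\rangle>0$.

Transport $\Psi$ back along this path. Each $\hat y^\nu$ with $\nu\in P$ is multiplied by $1$ plus terms $\hat y^{\nu'}$ with $\langle\nu',v\rangle>0$. Hence $\langle\cdot,v\rangle$ has the same minimum, and the same minimizers, on $P(Q)$ as on $P$.

If $v\in K$, this form is positive on $\Gamma(Q)\setminus0$, so $v$ lies on no outer wall by Lemma 2(a). If $v$ lies on the facet defined by $\nu$, then $\nu\in P(Q)$, and Lemma 2(b) applies. ∎

## 4. The wild case

Choose the initial seed so that $b_{12}=b>0$ and $b_{21}=-c$, with $bc\ge5$. Take $J=\{1,2\}$. Proposition 3 applies, since in rank 2 the negative quadrant is a cluster chamber. For now assume that $B$ is connected.

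### 4.1 An inequality in rank two

By (F1), a non-initial wall of $\mathfrak D(B_J)$ with exponent $\nu$ is the ray through $-B_J\nu$. The complement of $Z(B_J)$ is the open convex cone
$$\{-B_J(i,j)^T:\ i,j\in\mathbb R_{>0},\ ci^2-bc\,ij+bj^2<0\}\tag{5}$$
(see [Y3, Example 2.20]).

Apply Lemma 2(b) to the matrix $B_J$ and the subsets $\{1\}$ and $\{2\}$. The corresponding sections $\Psi$ take the values $\hat y_2(1+\hat y_1)^b$ and $\hat y_1(1+\hat y_2)^c$. So there are walls with exponents $(j,1)$ for $0\le j\le b$, and $(1,j)$ for $0\le j\le c$.

If $b\ge c$, put
$$(\nu_1,\nu_2)=\begin{cases}((1,1),(2,1))&\text{if }c\ge2,\\((2,1),(3,1))&\text{if }c=1.\end{cases}$$
If $c>b$, interchange $b$ with $c$ and the two coordinates. In each case $\nu_1,\nu_2$ are exponents of walls and form a basis of $\mathbb Z^2$. Substitution shows that the vectors $w_i=-B_J\nu_i$ lie in (5). Set
$$S=\mathbb R_{>0}w_1+\mathbb R_{>0}w_2,\qquad m=w_1+w_2,\qquad u_1=2w_1-w_2,\qquad u_2=2w_2-w_1,$$
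so that $u_1+u_2=m$. Regard $\mathbb Z^J$ as a sublattice of $\mathbb Z^n$. For $\nu\in\mathbb N^n$, put
$$H_\nu=y^\nu\vartheta^J_{m+B\nu}+y^{-\nu}\vartheta^J_{m-B\nu}.$$

**Lemma 4.** If $\bar Q\in S$, then
$$\bigl(\vartheta^J_{u_1}\vartheta^J_{u_2}+2H_{\nu_1}+2H_{\nu_2}-2\vartheta^J_m\bigr)_Q\ \ge\ -x^m.$$

*Proof.* Work with broken lines in the plane. Write $\vartheta^J_{m,Q}=x^m+\Sigma_{\rm in}+\Sigma_{\rm out}$, separating the lines whose first bend is in $S$ from those whose first bend is not. It suffices to prove
$$\Sigma_{\rm out}\le(H_{\nu_1}+H_{\nu_2})_Q,\qquad x^m+2\Sigma_{\rm in}\le(\vartheta^J_{u_1}\vartheta^J_{u_2})_Q.$$

*First inequality.* The initial segment of a line counted in $\Sigma_{\rm out}$ reaches a point $R\in\mathbb R_{>0}w_i$, for $i=1$ or $2$. Put $t=\hat y^{\nu_i}$. Crossing at $R$ multiplies $x^m$ and $x^mt^{\pm1}$ by the same series $f\in(1+t)\mathbb N[[t]]$.

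Keep the part of the line after $R$, and replace the part before $R$ by a straight ray carrying $x^mt$ or $x^mt^{-1}$. By (2), $(t+t^{-1})f\ge f$. So the resulting lines contribute at least as much to $H_{\nu_i}$ as the original line contributes to $\Sigma_{\rm out}$. No new line is used twice, since $R$ is its first point on $\mathbb Rw_i$.

*Second inequality.* A bend in $S$ adds $iw_1+jw_2$ to the velocity, with integers $i,j\ge1$. After its first bend, a line $\gamma$ counted in $\Sigma_{\rm in}$ therefore has velocity in $\overline S$, and it stays in $S$.

Normalize $\det(w_1,w_2)=1$. As in [CGM], the angular momentum $\det(\gamma,\gamma')$ is constant, since each bend changes the velocity by a multiple of the position. It has the sign of $\det(m,\bar Q)$. After interchanging the indices if necessary, we may assume it is positive.

We construct a line $\tilde\gamma$ for $u_1$, ending at $\bar Q$, which bends on the same rays as $\gamma$ and by the same powers of $\hat y$. Its velocities must be those of $\gamma$ plus $u_2$. For $R=s_1w_1+s_2w_2\in S$,
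$$\det(R,u_2)=2s_1+s_2>0.\tag{6}$$
Suppose a segment of $\gamma$ runs from $R$ to $R'$ with velocity $\xi$. Then $\det(R,R')$, $\det(R,\xi+u_2)$ and $\det(R',\xi+u_2)$ are positive. Hence $\xi+u_2=\alpha R'-\beta R$ with $\alpha,\beta>0$. Travelling backwards from the ray of $R'$ with this velocity, one reaches the ray of $R$. So $\tilde\gamma$ can be constructed backwards from $\bar Q$, and $\gamma\mapsto\tilde\gamma$ is injective.

On the ray of $R$, the wall function is raised to a power proportional to $\det(R,\text{velocity})$. By (6), this power is larger for $\tilde\gamma$ than for $\gamma$. At the first bend it is at least twice as large, because
$$\det(R,-u_1)=s_1+2s_2\ge2(s_2-s_1)=2\det(R,-m).$$
A nonnegative series $f$ with constant term $1$ satisfies $f^2-1\ge2(f-1)$. So the coefficient of $\tilde\gamma$ is at least twice that of $\gamma$. Thus $x^{u_2}\vartheta^J_{u_1,Q}\ge x^m+2\Sigma_{\rm in}$. Since $\vartheta^J_{u_2,Q}\ge x^{u_2}$, we are done. ∎

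### 4.2 A positive element with a negative theta coefficient

The next lemma is in the spirit of the unfreezing lemmas of [MQ].

**Lemma 5.** Let $u\in\mathbb Z^n$. For all large $N$, we have $\vartheta_{u+N\rho}\in\mathcal A_\bullet$, and $\vartheta_{u+N\rho,Q}=x^{N\rho}\vartheta^J_{u,Q}$ for every $Q\in K$.

*Proof.* The seeds reached by mutations in $J$ contain $x_3,\dots,x_n$, and variables whose $g$-vectors project to $\pm e_1,\pm e_2$. For large $N$, some product of these variables has $g$-vector $u+N\rho$.

On the positive orthant, this product dominates $\vartheta_{u+N\rho}$ and involves no $y_k$ with $k\notin J$. So $\vartheta_{u+N\rho}$ is polynomial, and its broken lines ending there bend only on inner walls. The equality therefore holds on the positive orthant. By Proposition 3 it holds throughout $K$.

This element lies in $\mathcal U_\bullet$, hence in the upper cluster algebra of the rank 2 seed obtained by freezing and inverting $x_3,\dots,x_n$. That seed is acyclic and of full rank, so its upper cluster algebra equals its cluster algebra [BFZ]. Increasing $N$ clears the frozen denominators. ∎

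Let $\Omega=\{v\in K:\bar v\in S\}$. By Lemma 1 and (5), this open cone meets no cluster chamber. Let $\mathcal N$ consist of $\nu_1$, $\nu_2$ and the elements of $P$ defining facets of $K$. By Proposition 3, each generic point of a facet of $\Omega$ lies on a wall in that facet's hyperplane with exponent in $\mathcal N$.

Moreover $B\nu\ne0$ for $\nu\in\mathcal N$. For unit vectors this follows from connectedness. For other exponents it follows from (F1), since every wall contains $0$.

For large $N$, put $m^*=m+N\rho\in\Omega$ and
$$F=x^{N\rho}\Bigl(\vartheta^J_{u_1}\vartheta^J_{u_2}+2H_{\nu_1}+2H_{\nu_2}-2\vartheta^J_m+\sum_{\nu\in\mathcal N}H_\nu\Bigr).$$
We evaluate this formula on $K$ and extend it to a section of $\mathfrak D(B)$.

The product $\vartheta^J_{u_1}\vartheta^J_{u_2}$ is $\vartheta^J_m$ plus a finite sum of terms $y^\nu\vartheta^J_{m+B\nu}$ with $0\ne\nu\in\mathbb N^J$. For these $\nu$ we also have $B\nu\neq0$. So for large $N$, Lemma 5 gives a finite expression
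$$F=\sum_r y^{\mu_r}\vartheta_{m_r}-\vartheta_{m^*}\in\mathcal A_\bullet,\qquad m_r\ne m^*,\tag{7}$$
in which every theta function satisfies the conclusion of that lemma. Lemma 4 gives
$$F_Q\ge x^{m^*}(\hat y^\nu-1+\hat y^{-\nu})\qquad(Q\in\Omega,\ \nu\in\mathcal N).\tag{8}$$

**Proposition 6.** We have $F_Q\ge0$ for all $Q\notin\Omega$. In particular, $F$ is positive.

*Proof.* Suppose not. Among monomials with a negative coefficient at some $Q\notin\Omega$, choose $y^\mu x^q$ of least degree. Work modulo higher degrees, so that only finitely many hyperplanes matter. Include among them those bounding $\Omega$.

Follow the ray $Q+sq$, $s\ge0$. Consider points $Q'$ just before and $Q''$ just after a crossing, and assume that $Q'\notin\Omega$ and that the coefficient at $Q'$ is negative. Let $\lambda$ be the form for crossing from $Q''$ to $Q'$. Then $\lambda(q)>0$.

Let $G$ be the part of $F_{Q''}$ consisting of the terms whose $x$-exponent $q'$ satisfies $\lambda(q')=\lambda(q)$. The corresponding part of $F_{Q'}$ is $Gf$, where $f$ is a product of positive powers of the binomials $1+\hat y^\nu$ of the walls crossed.

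Suppose $Q''\in\Omega$. Then one of these binomials has $\nu\in\mathcal N$. The three monomials in (8) have the same value of $\lambda$, so either $G\ge0$ or $G\ge x^{m^*}(\hat y^\nu-1+\hat y^{-\nu})$. By (2), $Gf\ge0$, a contradiction.

Hence $Q''\notin\Omega$. By minimality, the terms of $G$ of lower degree are nonnegative. So the coefficient of $y^\mu x^q$ at $Q''$ is at most its coefficient at $Q'$, and is still negative.

Thus the ray never enters $\Omega$, and the coefficient stays negative. By (4), the coefficient of $y^\mu\vartheta_q$ in $F$ is negative, so $q=m^*$ by (7). But $m^*$ lies in the open cone $\Omega$, so the ray does enter $\Omega$. This is a contradiction. ∎

### 4.3 Proof of Theorem A(1)

If $B$ is disconnected, carry out the construction in the component containing $J$. Mutations in other components do not affect the resulting elements. By (7),
$$\sigma\vartheta_{m^*}+\sigma F=\sum_r\sigma(y^{\mu_r})\,\sigma\vartheta_{m_r}\tag{9}$$
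is a relation among positive elements of $\mathcal A$.

Let $\vartheta_u$ be any theta function in (9). Specialize $\mathbb P$ and $x_3,\dots,x_n$ to $1$. This takes nonzero positive elements of $\mathcal U$ to nonzero positive elements of the coefficient-free cluster algebra of $B_J$. By Lemma 5, it takes $\sigma\vartheta_u$ to a rank 2 theta function. Rank 2 theta functions are greedy elements [CGM], and greedy elements are indecomposable [LLZ1]. So $\sigma\vartheta_u$ is indecomposable in every intermediate algebra $\mathcal R$.

The $x$-exponents of $\sigma\vartheta_u$ include $u$ and lie in $u+\mathbb NBe_1+\mathbb NBe_2$. Since $Be_1$ and $Be_2$ are linearly independent, these exponents determine $u$. Hence $\sigma\vartheta_{m^*}$ is not a $\mathbb P$-multiple of any $\sigma\vartheta_{m_r}$.

Write $\sigma F$ as a sum of indecomposable positive elements of $\mathcal R$, by induction on the sum of its integer coefficients in one cluster. Then (9) becomes a nontrivial linear relation among indecomposables. ∎

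## 5. The fans of $X_7$ and $X_6$

The quiver $X_7$ consists of three triangles $0\to a_i\Rightarrow b_i\to0$, for $i=1,2,3$. A *configuration* assigns real values $c,\alpha_i,\beta_i$ to $0,a_i,b_i$. It is *good* if it lies in $Z(X_7)$.

By (3), mutation at a vertex of value $z$ negates that value. It adds $z_+$ to the tail of each incoming arrow and $z_-$ to the head of each outgoing arrow. Goodness is a closed condition, is invariant under mutation, and holds when all values are nonnegative. Put
$$\delta=2c+\sum_i(\alpha_i+\beta_i),\qquad \ell(\alpha,\beta)=\max(|\alpha+\beta|,\alpha-\beta),\qquad\ell_i=\ell(\alpha_i,\beta_i).$$
We call $\ell$ the *length* of a pair.

Mutation at $a_i$ or $b_i$ reproduces the quiver with these two vertices interchanged. It preserves $\delta$ and all lengths, and acts on the $i$-th pair by
$$\tau(\alpha,\beta)=(\beta+2\alpha_-,-\alpha)\qquad\text{or}\qquad\tau^{-1}(\alpha,\beta)=(-\beta,\alpha+2\beta_+).$$
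A pair of length zero has the form $(-j,j)$ with $j\ge0$. As for the Kronecker fan, a power of $\tau$ takes every other pair to a *normal form* $(q,p)$ with $q>0$ and $p\ge0$. One more application of $\tau$ gives $(p,-q)$.

**Lemma 7.** If $\ell_1+\ell_2+\ell_3-2\min_i\ell_i\le\delta$, the configuration is good.

*Proof.* By perturbation we may assume all $\ell_i>0$. Put the pairs in normal form. Then $c\ge-\min_i\ell_i$, and we may assume $s=-c>0$. Put $t_i=s-\alpha_i\le s$ and $I=\{i:t_i>0\}$. Perform the following steps, stopping once all values are nonnegative.

1. Mutate at $0$, then at each $a_i$ with $i\in I$. The values are now $|t_i|$ at $a_i$, $\min(\beta_i,\ell_i-s)\ge0$ at $b_i$, and $s-\sum_{i\in I}t_i$ at $0$.
2. If the last value is negative, then $|I|\ge2$, and the only arrows leaving $0$ are $0\to a_i$ for $i\in I$. Mutate at $0$. The value at such an $a_i$ becomes $s-\sum_{j\in I\setminus i}t_j$, which is nonnegative if $|I|=2$.
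3. If $|I|=3$, the quiver is now $0\to b_i\Rightarrow a_i\to0$. Mutate at those $a_i$ whose value is negative. Only the value at $0$ decreases. Up to symmetry these vertices are $\{a_1\}$, $\{a_1,a_2\}$ or all three. The value at $0$ becomes $t_1$, $s-t_3$ or $2s-t_1-t_2-t_3$, respectively.
4. Only the last of these can be negative. In that case the quiver is the original one, and mutation at $0$ leaves $s-t_i\ge0$ at $a_i$. ∎

**Lemma 8.** Suppose the first pair is in normal form or has length zero. Put
$$\kappa=\delta-\alpha_2-\beta_2-\alpha_3-\beta_3,\qquad R=\max(\ell_1,|\kappa|),\qquad U=\tfrac{\kappa+R}2,\qquad L=\tfrac{\kappa-R}2.$$
Mutation at $0,a_1,b_1$, in that order, gives a configuration on $X_7$ with the same $\delta$ and $\ell_1$. Its other two pairs are
$$(\beta_2+U,\ \alpha_3+L),\qquad(\beta_3+U,\ \alpha_2+L).$$

*Proof.* After the first mutation, the arrows are $a_i\to0\to b_i$, $a_i\to b_i$, and $b_i\to a_j$ for $i\ne j$. After the second, $b_1$ has arrows from $0,b_2,b_3$ and to $a_1,a_2,a_3$. After the third, the quiver is $X_7$ with centre $b_1$ and double arrows $0\Rightarrow a_1$, $b_2\Rightarrow a_3$, $b_3\Rightarrow a_2$.

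The values at which we mutate are $c$, then $e=\alpha_1+c_-$, then
$$h=\beta_1+c_++e_-=\min(\beta_1+c_+,\ell_1+c).$$
The vertices $b_2,b_3$ gain $c_++e_++h_+$, and $a_2,a_3$ gain $c_-+h_-$. These two gains sum to $2c+\ell_1=\kappa$. The second equals $c_-+(c+\ell_1)_-=\min(0,c,\kappa)=L$, so the first equals $U$.

The new first pair is $(-c+e_-+h_+,\,-e+h_-)$. If $e\le0$, its sum is $\ell_1$ and its second entry is nonnegative. If $e>0$, it is $(\beta_1-c_-,-e)$. In both cases its length is $\ell_1$. The new central value is $-h$, and summing shows that $\delta$ is unchanged. ∎

**Proposition 9.** We have $Z(X_7)=\{\delta\ge0\}$ and $Z(X_6)=\mathbb R^6$.

*Proof.* Suppose some configuration with $\delta>0$ is not good. Such configurations form an open cone, so there is an integral one. Choose an integral one with $\ell_1+\ell_2+\ell_3$ minimal. Order the pairs so that $\ell_1\le\ell_2\le\ell_3$, and put the first in normal form if $\ell_1>0$. By Lemma 7,
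$$T:=\ell_2+\ell_3>\delta+\ell_1.$$
We obtain a contradiction by decreasing $T$ or by proving goodness.

**Case 1: $\ell_2>0$.** Let $(q_2,p_2)$ and $(q_3,p_3)$ be normal forms. Put $p=p_2+p_3$ and $q=q_2+q_3$, so that $T=p+q$.

*Suppose $p<\delta$.* Apply Lemma 8 to $(q_2,p_2),(q_3,p_3)$. Here $R=-\kappa=T-\delta$, so $0<R<q$. The new pairs are $(p_2,q_3-R)$ and $(p_3,q_2-R)$. Their total length is at most $p+|q_2-R|+|q_3-R|<T$.

*Suppose $p=\delta$.* Apply Lemma 8 to $(q_2,p_2),(p_3,-q_3)$. Here $\kappa=q_3-q_2$ and $R<q$. The new pair $(p_2+U,p_3+L)$ has length at most $p+R<T$. The other has sum $0$ and difference $R-q<0$, so it has length zero.

*Suppose $p>\delta$.* Apply Lemma 8 to $(p_2,-q_2),(p_3,-q_3)$. Here $\kappa=\delta-p+q$, so $\delta+R<T$. The new lengths are
$$\max(|\delta-p_2+q_3|,\ R-q_2-p_3),\qquad\max(|\delta-p_3+q_2|,\ R-q_3-p_2).$$
The two first entries sum to $\max(|\delta+\kappa|,\ell_3-\ell_2)<T$. The two second entries sum to $2R-T<T$. Each mixed sum is at most $\delta+R<T$.

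**Case 2: $\ell_1=\ell_2=0$.** Let the second pair be $(-j,j)$ and the third $(\alpha,\beta)$. Apply Lemma 8, and then apply $\tau$ to the second pair and $\tau^{-1}$ to the third. This gives
$$(\alpha+\kappa_-,\,-j-\kappa_+),\qquad(j-\kappa_-,\,\beta+\kappa_+),$$
with $\kappa$ unchanged. A second application of Lemma 8 restores the second pair. The total effect on the third is
$$(\alpha,\beta)\mapsto(\beta+2\kappa_+,\ \alpha+2\kappa_-),\qquad\kappa=\delta-\alpha-\beta.\tag{10}$$
Let $(q,p)$ be a normal form of the third pair.

*Suppose $p>\delta$.* Apply (10) to $(p,-q)$. Then $\delta+|\kappa|<T$, and the new length is $\max(|\delta+\kappa|,2|\kappa|-T)<T$.

*Suppose $p<\delta$.* We prove goodness, allowing real values. Put $\varepsilon=\delta-p$. If $q\le\varepsilon$, Lemma 7 applies. Otherwise (10) sends $(q,p)$ to $(p,2\varepsilon-q)$. If $q\le2\varepsilon$, this has length less than $\delta$, and Lemma 7 applies. If $q>2\varepsilon$, applying $\tau^{-1}$ gives $(q-2\varepsilon,p)$, and we repeat. The process terminates.

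*Suppose $p=\delta$.* Increasing $c$ slightly gives the preceding situation. So the configuration is a limit of good ones.

Thus $Z(X_7)\supseteq\{\delta\ge0\}$. Seven [S2] proved that this fan lies in a half-space, so equality holds.

Deleting $b_3$ gives a quiver of type $X_6$. The half-space $\{\delta\ge0\}$ projects onto $\mathbb R^6$, so Lemma 1 gives $Z(X_6)=\mathbb R^6$. ∎

The only other quiver in the class of $X_7$ is obtained by mutation at $0$ [DO]. There $\delta$ becomes the sum of all coordinates, so $Z$ is again a half-space.

## 6. Proof of Theorem B

We use induction on the rank. By Proposition 9 and the results quoted in the introduction, only the last four types in (1) remain. They have rank $n=4$ or $6$. Matrices with the same diagram are conjugate by a positive diagonal matrix, which intertwines the rules (3). So density depends only on the diagram.

We use the following known facts.

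**(T1)** These four types have reddening sequences [GK, Theorem 4.14]. That is, the negative orthant is a cluster chamber. This property is invariant under mutation, since (3) takes the negative orthant to a cone adjacent to it (cf. [Mu1]).

**(T2)** Each has an unfolding $\tilde B$ of tubular type, meaning $D_4^{(1,1)}$ or $E_{6,7,8}^{(1,1)}$ [FST, GK]. After rescaling coordinates, $\mathbb R^n$ is thus the space of vectors constant on the blocks of the unfolding. The map (3) for $B$ is the restriction of the composite of the mutations in one block.

**(T3)** The clusters of $\tilde B$ correspond to the tilting sheaves $T$ on a tubular weighted projective line. Its cluster variables correspond to the exceptional sheaves $X$ [BKL, BG]. The $g$-vector of $X$ relative to $T$ is its index in the cluster category [DK]. When $\operatorname{Ext}^1(T,X)=0$, this is the class $[X]\in K_0$, written in the basis of summands of $T$.

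**(T4)** The Euler quadratic form $\chi$ on $K_0$ is positive semidefinite with radical of rank 2, and $\chi(X)=1$ for exceptional $X$. For indecomposable sheaves, $\operatorname{Ext}^1(Y,X)=0$ if $Y$ has smaller slope than $X$. Derived autoequivalences act on the cluster category. They act on slopes by fractional linear maps, transitively on $\mathbb Q\cup\{\infty\}$ [LM].

**Step 1: proper subdiagrams have dense fans.** By (T1) and Lemma 1, every principal submatrix in every seed has the negative orthant as a cluster chamber. So none of its components has its fan in a half-space. By induction, every proper principal submatrix has a dense fan.

Now let $v\in\partial Z(B)$. Write $v=\lim_j v_j$, where $v_j=\sum_i c_{ij}g_{ij}$ lies in a cluster chamber with $g$-vectors $g_{1j},\dots,g_{nj}$.

**Step 2: all $c_{ij}$ tend to zero.** Otherwise $c_{ij}\ge\varepsilon>0$ for some $i$, along a subsequence. Each chamber lies in an orthant, so $\varepsilon\|g_{ij}\|_1\le\|v_j\|_1$. We may therefore assume that $g_{ij}$ is constant. After changing the initial seed, it is $e_k$.

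Form the cone $K$ of Section 3 for $J=\{1,\dots,n\}\setminus\{k\}$. A cluster chamber containing $e_k$ meets $K$, and so lies in $\overline K$ by Proposition 3. Hence $v\in\overline K+\varepsilon e_k\subseteq K$.

We claim that $K\subseteq Z(B)$. Let $Q\in K$, with $\bar Q$ in a cluster chamber of $B_J$. Join the positive orthant of $\mathbb R^J$ to $\bar Q$ by a path with finitely many crossings. Lift it into $K$ by taking the $k$-th coordinate large, and finish along $L_Q$. The lift meets no outer wall, so $Q$ lies in a cluster chamber. By Step 1 such $Q$ are dense in $K$, which proves the claim. Thus $v$ is an interior point of $Z(B)$, a contradiction.

**Step 3: the boundary is small.** By (T2) and (T3), $v_j$ is a nonnegative combination of the $g$-vectors of a fixed number of exceptional sheaves $X_{aj}$. By Step 2 the coefficients tend to zero.

Pass to a subsequence along which the slope of each $X_{aj}$ converges in $\mathbb R\cup\{\infty\}$. After an autoequivalence, all the limits are finite. Twisting a tilting bundle by a sufficiently negative line bundle gives a tilting bundle $T$ with $\operatorname{Ext}^1(T,X_{aj})=0$ for all $a$ and all large $j$.

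In the seed $T$, all these $g$-vectors satisfy $\chi=1$. Since $\sqrt\chi$ is a seminorm, $\chi(v_j)\to0$. So, in that seed, $v$ lies in the two-dimensional radical.

There are countably many seeds, and changes of seed are piecewise linear. Hence $\partial Z(B)$ lies in a countable union of subspaces of dimension at most 2. If $Z(B)\ne\mathbb R^n$, every segment from its interior to its complement meets this union. Since $n\ge4$, a general such segment does not. Therefore $Z(B)=\mathbb R^n$. ∎

## 7. Proof of Theorem A(2)

Let $B$ be tame. By Theorem B, $Z=Z(B)$ is a product of vector spaces and half-spaces. In particular it is a convex cone.

We first check that $Z$ is invariant under translation by the image of $B$. It suffices to treat a connected $B$ with $Z$ bounded by a hyperplane $H$. The two linear pieces $L_\pm$ of (3) satisfy $L_+v=L_-(v+v_kBe_k)$. There are cluster chambers on both sides of $e_k^\perp$, so $H\ne e_k^\perp$. By Theorem B for the mutated matrix, (3) maps $H$ to a hyperplane. Hence $L_+H=L_-H$, which forces $Be_k\in H$.

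Let $\Lambda$ be the set of $m\in Z\cap\mathbb Z^n$ for which $\vartheta_m$ is polynomial. For $u,u'\in\Lambda$, the product $\vartheta_u\vartheta_{u'}$ is a finite sum of polynomial terms $y^\nu\vartheta_{u+u'+B\nu}$. Their indices lie in $\Lambda$. Hence
$$\mathcal R=\sum_{m\in\Lambda}\mathbb{ZP}\,\sigma\vartheta_m$$
is an algebra. By (F4), it is an intermediate algebra, and each $\sigma\vartheta_m$ is positive.

Let $f=\sum_u c_u\,\sigma\vartheta_u$ be a finite sum with $u\in\Lambda$ and $c_u\in\mathbb{ZP}$, and fix $m\in\Lambda$. Consider points $Q=m+Q_0$, with $Q_0$ generic in the positive orthant.

If $y^\mu x^m$ occurs in $\vartheta_{u,Q}$, then it occurs in $\vartheta_{u,Q_0}$: prolong the last segment of the broken line to $Q_0$. Now $\vartheta_{u,Q_0}$ is a fixed Laurent polynomial. So only finitely many pairs $(\mu,u)$ can occur, independently of $Q_0$. By (4), once $Q_0$ is small enough, the only one is $(0,m)$, with coefficient $1$.

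The translate by $m$ of the open positive orthant is an open subset of $Z$. We may therefore choose such a $Q$ in a cluster chamber. Expand $f$ in the corresponding cluster. By (F4), the Laurent monomial of $g$-vector $m$ has coefficient $\pi c_m$ for some $\pi\in\mathbb P$.

Thus $f=0$ forces $c_m=0$, and positivity of $f$ forces $c_m\in\mathbb{NP}$. The elements $\sigma\vartheta_m$, $m\in\Lambda$, form an atomic basis of $\mathcal R$. ∎
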